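\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bF}{\boldsymbol{F}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Asymptotic Bethe Ansatz and hydrodynamics]
{Asymptotic Bethe Ansatz and hydrodynamics for hyperbolic quantum Calogero-Moser and Ruijsenaars-Schneider systems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that Sutherland's asymptotic Bethe Ansatz gives the exact pressure and ground state energy, at every temperature and chemical potential, of the repulsive hyperbolic quantum Calogero-Moser gas and of the lattice hyperbolic Ruijsenaars-Schneider gas (with or without Morse term). For the lattice gas on the line we also derive generalized hydrodynamics from the Schr\"odinger equation, without assuming local equilibrium. Both results come from the bispectral dual system, which expresses the particle positions through the scattering data.
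\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
Quantum particles that repel each other through the hyperbolic Calogero-Moser potential keep their momenta in a collision, and their scattering matrix is a product of two-particle phases \cite{sut:beautiful}. Ruijsenaars established the same behavior for the hyperbolic Ruijsenaars-Schneider system on a lattice \cite{rui:factorized}, and van Diejen and Emsiz did so in the presence of a Morse term \cite{die-ems:morse}. These results concern finitely many particles that fly apart. Sutherland's \emph{asymptotic Bethe Ansatz} \cite{sut:thermo,sut:brief,sut:beautiful} is the hypothesis that the two-particle phase also determines the gas at positive density. One imposes Bethe equations on the asymptotic form of the wave function and then computes the pressure in the manner of Yang and Yang \cite{yan-yan}. For the delta Bose gas the asymptotic form is exact, and the Yang-Yang formula was proved in \cite{dor-lew-pul}. For the inverse-square potential it can be checked against the explicit spectrum on the circle. Neither route is open for the hyperbolic models, where the particles of a dense gas never leave each other's range. The customary justification through the virial expansion presupposes its convergence, and to our knowledge the hypothesis has remained unproved.

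The corresponding hypothesis out of equilibrium is generalized hydrodynamics \cite{ber-etal,cas-doy-yos,spo}. It has been derived for several classical systems, recently for the Toda lattice \cite{agg-nic}. On the quantum side, an exact transport equation for the Calogero model is given in \cite{bul-ess}. Doyon and H\"ubner \cite{doy-hub} proposed a derivation for the delta Bose gas by means of wave packets, and singled out the sum over permutations in the wave function as an obstacle to completing it.

Below we prove the Yang-Yang formula for both hyperbolic models (Theorem \ref{pressure:thm}) and the hydrodynamic limit for the lattice model (Theorem \ref{hydro:thm}). No asymptotics of the eigenfunctions are used. Instead we observe that each integral of the bispectral dual system is a sum of exponentials of first-order differential operators built from the scattering shift. Combined with the triangularity of the eigenfunctions, this locates the particles in terms of the scattering data, uniformly in the state and at any density (Proposition \ref{dual:prp} and Theorem \ref{position:thm}). The classical prototype is Ruijsenaars' action-angle map \cite{rui:action}. The picture of a gas of wave packets is that of \cite{doy-hub}, and the integrated form of the hydrodynamic equation is due to H\"ubner and Doyon \cite{hub-doy}.

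Section \ref{sec2} introduces the two models and lists the known facts that we need. In Section \ref{sec3} the positions are expressed through the scattering data. Sections \ref{sec4} and \ref{sec5} treat the thermodynamics and the hydrodynamics, respectively.

\section{Hyperbolic particle systems}\label{sec2}

\subsection{Hamiltonians}
We treat two cases in parallel.

\emph{Case} (C). Let $g\geq 1$, $\alpha:=1$ and $\mathcal{C}_n:=\{x\in\R^n\mid x_1>\cdots>x_n\}$. The Calogero-Moser Hamiltonian in $L^2(\mathcal{C}_n)$ is the Friedrichs extension of
\begin{equation}
H:=-\sum_{j}\partial_{x_j}^2+\sum_{j<k}\frac{g(g-1)}{2\sinh^2\frac12(x_j-x_k)} .
\end{equation}
Test functions are elements of $C_c^\infty(\mathcal{C}_n)$. We put $G=\hat G:=\R$ and $E(\xi):=\xi^2$.

\emph{Case} (L). Let $g,\alpha>0$, $q:=e^{-\alpha}$, $t:=q^g$, and let $\mathcal{C}_n$ consist of the points
\begin{equation}
x_j=\lambda_j+\tfrac{n-1}{2}+g\bigl(\tfrac{n+1}{2}-j\bigr),\qquad \lambda\in\Z^n,\quad \lambda_1\geq\cdots\geq\lambda_n .
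\end{equation}
Thus $x_j-x_{j+1}\geq g$. For $J\subset\{1,\ldots,n\}$ let $e_J$ be the sum of the unit vectors $e_j$, $j\in J$. The Ruijsenaars-Schneider operators in $\ell^2(\mathcal{C}_n)$ are
\begin{equation}\label{Sl}
(S_l\Psi)(x):=\sum_{\substack{|J|=l\\ x+e_J\in\mathcal{C}_n}}\Psi(x+e_J)\prod_{j\in J,\,k\notin J}w\bigl(|x_j-x_k+\tfrac12|-\tfrac12\bigr),
\end{equation}
where
\[
w(r):=\left(\frac{(1-q^{r+g})(1-q^{r+1-g})}{(1-q^r)(1-q^{r+1})}\right)^{1/2},
\]
and the Hamiltonian is $H:=S_1+S_1^*$. Test functions are the finitely supported ones. We put $G:=\R/2\pi\Z$, $\hat G:=\Z$ and $E(\xi):=2\cos\xi$.

\subsection{Diagonalization and dual integrals}
With $(z)_\infty:=\prod_{l\geq0}(1-zq^l)$, set
\[
\gamma(u):=\frac{\Gamma(g-iu)}{\Gamma(1-iu)}\quad\text{(C)},\qquad
\gamma(u):=\frac{(qe^{iu})_\infty}{(te^{iu})_\infty}\quad\text{(L)}.
\]
This function is holomorphic, nonzero and polynomially bounded for $\operatorname{Im}u\geq0$. For $B\subset\{1,\ldots,n\}$ let
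\[
W(\xi):=\prod_{j<k}|\gamma(\xi_j-\xi_k)|,\qquad \Gamma_B(\xi):=\prod_{j\in B,\,k\notin B}\gamma(\xi_j-\xi_k).
\]
The Fourier transform of a test function is $\bF\Psi:=W\hat\Psi$, with
\begin{align*}
\hat\Psi(\xi)&:=\nu_n\prod_{j<k}(\xi_j-\xi_k)\int_{\mathcal{C}_n}\Psi(x)F_{-i\xi}(x)\delta(x)\,dx &&\text{(C)},\\
\hat\Psi(\xi)&:=\prod_{j<k}(e^{-i\xi_j}-e^{-i\xi_k})\sum_{x\in\mathcal{C}_n}\nu_\lambda\Psi(x)P_\lambda(e^{-i\xi};q,t)&&\text{(L)}.
\end{align*}
Here $F_\zeta$ is the Heckman-Opdam hypergeometric function of $GL_n$ with $F_\zeta(0)=1$, $\delta(x):=\prod_{j<k}\sinh^g\frac12(x_j-x_k)$, $P_\lambda$ is the Macdonald polynomial, and $\nu_n,\nu_\lambda$ are positive normalizing constants. Let $\boldsymbol{e}_k$ denote the elementary symmetric polynomials, and put $c_k:=0$ in case (C) and $c_k:=\frac12(1-g)k(n-k)$ in case (L). We use three known facts.

\smallskip
(F1) \emph{$\bF$ extends to a unitary map onto the antisymmetric functions in $L^2(G^n)$, and it turns $H$ into multiplication by $\sum_jE(\xi_j)$. In case {\rm(L)} it turns $S_l$ into $\boldsymbol{e}_l(e^{i\xi})$. The reflection $x\mapsto(-x_n,\ldots,-x_1)$ becomes $\xi\mapsto-\xi$, up to a sign.}

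See \cite{opd} for (C), and \cite{rui:factorized}, \cite[Ch.~VI.6, VI.9]{mac} for (L). In case (C) the extension diagonalized by $\bF$ is the Friedrichs one. Indeed, by the Paley-Wiener theorem of \cite{opd} it has the form core $\delta\, C_c^\infty(\R^n)^{S_n}$, which lies in the Friedrichs form domain $H^1_0(\mathcal{C}_n)$.

\smallskip
(F2) \emph{Let $|B|=k$, and let $\Psi$ be a test function supported in $x_1+\cdots+x_k\leq M$. Then $\hat\Psi$ is entire, and $e^{-(M+c_k)s}\hat\Psi(\xi+ise_B)$ is bounded for $\xi\in G^n$, $s\geq0$. In case {\rm(C)} it decays rapidly in $\xi$, uniformly in $s$.}

In case (L) this is the triangularity of $P_\lambda$ in the dominance order, because $\sum_{j\leq k}(\lambda_j+n-j)=x_1+\cdots+x_k+c_k$. In case (C) it follows by partial integration from the bound $|F_\zeta(x)|\leq C_n\max_{\pi\in S_n}e^{\operatorname{Re}\langle\pi\zeta,x\rangle}$ of \cite[Sec.~6]{opd}.

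\smallskip
(F3) \emph{If $\Psi$ is a test function and $\Psi_1=\boldsymbol{e}_k(e^{\alpha x})\Psi$, then}
\begin{equation}\label{dual}
\hat\Psi_1(\xi)=e^{-\alpha c_k}\sum_{|B|=k}\frac{\Gamma_B(\xi+i\alpha e_B)}{\Gamma_B(\xi)}\,\hat\Psi(\xi+i\alpha e_B).
\end{equation}

The ratio $\gamma(u+i\alpha)/\gamma(u)$ equals $(g-iu)/(1-iu)$ in case (C) and $(1-te^{iu})/(1-qe^{iu})$ in case (L). After removal of the Vandermonde factor, Eq.~\eqref{dual} is therefore in case (C) the difference equation \cite{cha,die-ems:difference}
\[
\boldsymbol{e}_k(e^x)F_\zeta(x)=\sum_{|B|=k}F_{\zeta+e_B}(x)\prod_{j\in B,\,l\notin B}\frac{\zeta_j-\zeta_l+g}{\zeta_j-\zeta_l}.
\]
In case (L) it is Macdonald's $k$th difference equation for $P_\lambda(z;q^{-1},t^{-1})=P_\lambda(z;q,t)$ \cite[Ch.~VI, (4.14), (4.15)]{mac}.

For a function $f$ on $G$ we write $Q_f:=\bF^{-1}\bigl(\sum_jf(\xi_j)\bigr)\bF$, so that $H=Q_E$.

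\subsection{Scattering shift}
Let $\kappa_g(s):=(e^{-g|s|}-e^{-|s|})/(1-e^{-|s|})$, with $\kappa_g(0)=1-g$, and define
\begin{equation}\label{K}
K(u):=\int_\R\kappa_g(s)e^{isu}ds\quad\text{(C)},\qquad K(u):=\sum_{m\in\Z}\kappa_g(\alpha m)e^{imu}\quad\text{(L)}.
\end{equation}
In case (C), $K=2(\arg\gamma)'$ is the derivative of the two-particle scattering phase. In case (L), $K=2(\arg\gamma)'+1-g$. The function $K$ is real, even and integrable, and it is holomorphic and bounded in a strip around $G$. We write $\sK h:=(2\pi)^{-1}K*h$.

\begin{lemma}\label{kernel:lem}
{\rm(i)} If $g\leq1$, then $\sK$ has a nonnegative kernel of mass $1-g$. If $g\geq1$, then $(1-\sK)^{-1}=1-\sK'$, where the convolution $\sK'$ has a nonnegative kernel of mass $1-1/g$.

{\rm(ii)} For measurable $\vartheta:G\to[0,1]$, the equation $s=\frac1{2\pi}+\sK(\vartheta s)$ has a unique bounded solution, and $2\pi s\geq\min(1,1/g)$.
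\end{lemma}

\begin{proof}
For $g<1$, the function $\kappa_g(s)=e^{-g|s|/2}\cdot\sinh(\frac{1-g}{2}s)/\sinh(\frac s2)$ is a product of two positive definite functions. For $g>1$, use $(1-\kappa_g(s))^{-1}=1-\kappa_{1/g}(gs)$. This proves (i), and (ii) follows for $g\leq1$ from the Neumann series. For $g>1$ we have $(1-\sK')\sK=-\sK'$. The equation is then equivalent to $s=\frac{1}{2\pi g}+\sK'((1-\vartheta)s)$, and the Neumann series applies again.
\end{proof}

\section{Positions and scattering data}\label{sec3}

\subsection{The dual integrals as sums of exponentials}
In the full space $L^2(G^n)$ let $y_j:=i\partial_{\xi_j}$, $y_B:=\sum_{j\in B}y_j$ and $\Theta_B:=\arg\Gamma_B$. Consider the self-adjoint operators
\begin{equation}\label{YB}
Y_B:=y_B-\frac12\sum_{j\in B,\,k\notin B}K(\xi_j-\xi_k)=e^{-i\Theta_B}y_Be^{i\Theta_B}-c_{|B|}.
\end{equation}
Spectral projections are denoted by $\one(\cdot)$.

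\begin{proposition}\label{dual:prp}
Let $\Psi$ be a vector supported in $x_1+\cdots+x_k\leq M$. Then
\begin{subequations}
\begin{gather}
\one(Y_B>M)\bF\Psi=0\qquad(|B|=k),\label{support}\\
\bF\,\boldsymbol{e}_k(e^{\alpha x})\Psi=\sum_{|B|=k}e^{\alpha Y_B}\bF\Psi .\label{expsum}
\end{gather}
\end{subequations}
\end{proposition}

\begin{proof}
Let $\Psi$ first be a test function. Then $e^{i\Theta_B}\bF\Psi=W_B\Gamma_B\hat\Psi$, where $W_B:=W/|\Gamma_B|$ is invariant under translation along $e_B$. By (F2), the translate of $W_B\Gamma_B\hat\Psi$ over $se_B$ is an $L^2$-valued holomorphic function of $s$ in the upper half-plane. Its norm is at most $e^{(M+c_k)\operatorname{Im}s}$ times a polynomial in $\operatorname{Im}s$. Hence $W_B\Gamma_B\hat\Psi$ lies in the range of $\one(y_B\leq M+c_k)$, and $e^{\alpha y_B}$ acts on it as the translation over $i\alpha e_B$. The first statement is Eq.~\eqref{support}, and the second turns Eq.~\eqref{dual} into Eq.~\eqref{expsum}. Both equations extend to all $\Psi$ by continuity, since $e^{\alpha Y_B}$ is bounded on the range of $\one(Y_B\leq M)$.
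\end{proof}

Eq.~\eqref{support} shows that a bound on $x_1$ implies one on $Y_{\{1\}}$. Eq.~\eqref{expsum} provides a converse.

\begin{corollary}\label{edge:cor}
For every unit vector $\Psi$, $m\in\R$ and $r>0$,
\[
\|\one(m\leq x_1<m+1)\Psi\|\leq n\bigl(e^\alpha\|\one(Y_{\{1\}}>m-r)\bF\Psi\|+e^{-\alpha r}\bigr).
\]
\end{corollary}

\begin{proof}
Let $\Psi_1$ be a unit vector supported in $m\leq x_1<m+1$, and let $\Psi_2:=\Psi_1/\boldsymbol{e}_1(e^{\alpha x})$, so $\|\Psi_2\|\leq e^{-\alpha m}$. Proposition \ref{dual:prp} and the antisymmetry give
\[
\langle\Psi,\Psi_1\rangle=n\bigl\langle e^{\alpha Y_{\{1\}}}\one(Y_{\{1\}}\leq m+1)\bF\Psi,\bF\Psi_2\bigr\rangle .
\]
Now split the spectrum of $Y_{\{1\}}$ at $m-r$.
\end{proof}

\subsection{Wave packets}
Let $L$ be a large parameter, and let $n\leq RL$ with $R$ fixed. From now on $C,c$ denote positive constants independent of $n$ and $L$. Let $\chi(u)$ be the positive multiple of $e^{-Lu^2/2}$ (C) or $e^{L\cos u}$ (L) of unit norm in $L^2(G)$. For $z=(y,\xi)\in\hat G^n\times G^n$ put
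\[
\chi_z(\eta):=\prod_je^{-iy_j\eta_j}\chi(\eta_j-\xi_j),\qquad (V\psi)(z):=\int_{G^n}\psi(\eta)\overline{\chi_z(\eta)}\,d\eta .
\]
By Parseval's formula, $V$ is an isometry from $L^2(G^n)$ into $L^2(dz)$, where $dz:=(2\pi)^{-n}dy\,d\xi$ and $dy$ is Lebesgue or counting measure. So a unit vector $\Psi$ defines a probability measure $|V\bF\Psi|^2dz$, its \emph{Husimi measure}.

Let $u$ be a real function on $G$ whose derivative is holomorphic and bounded in a strip, and set
\[
Z_B:=Y_B+L\sum_{j\in B}u(\xi_j).
\]
The same expression, read as a function of $z=(y,\xi)$, is denoted by $Z_B^{\rm cl}$.

\begin{lemma}\label{packet:lem}
For $\theta=\pm L^{-1/2}$ and $\psi$ in the domain of $e^{\theta Z_B}$,
\[
\|e^{\theta Z_B^{\rm cl}}V\psi\|\leq C^{|B|}\|e^{\theta Z_B}\psi\| .
\]
The constant $C$ depends on $u$ only through $u'$.
\end{lemma}

\begin{proof}
Write $Z_B=y_B+U(\xi)$ and $k=|B|$. The suprema $d_j$ of $|\partial_jU|$ over a fixed complex strip satisfy $d_j\leq CL$ and $\sum_jd_j\leq CkL$. We may assume that $\psi$ has bounded $Z_B$-spectrum. The formula
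\[
(e^{isZ_B}\psi)(\eta)=\exp\Bigl(i\int_0^sU(\eta-s'e_B)\,ds'\Bigr)\psi(\eta-se_B)
\]
then continues $\psi(\eta-se_B)$ analytically to $s=-i\theta$. Since $\theta^2\sum_jd_j\leq Ck$, it yields
\[
|\psi(\eta+i\theta e_B)|\leq C^ke^{-\theta U(\eta)}|(e^{\theta Z_B}\psi)(\eta)| .
\]
Moreover, $|\chi(\,\cdot+i\theta)|\leq e\chi$. We shift the contour in $V\psi$ over $i\theta e_B$ and apply Parseval's formula in $y$, to obtain
\[
\|e^{\theta Z_B^{\rm cl}}V\psi\|^2\leq C^k\iint|(e^{\theta Z_B}\psi)(\eta)|^2e^{2\theta(U(\xi)-U(\eta))}\prod_j\chi(\eta_j-\xi_j)^2\,d\xi\,d\eta .
\]
Under $\chi(r)^2dr$, each exponential moment of $\sqrt L\,|r|$ is bounded uniformly in $L$. The integral over $\xi$ is therefore at most $\prod_je^{Cd_j/L}\leq C^k$.
\end{proof}

Let $\Psi$ be a unit vector supported in $\max_j|x_j|\leq M$. We combine Eq.~\eqref{support} and Lemma \ref{packet:lem} for $|B|=1$, $u=0$ with Chebyshev's inequality and the reflection symmetry. This shows that, with Husimi probability at least $1-Cne^{-L^{1/4}}$,
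\begin{equation}\label{box}
|y_j|\leq M+\frac12\sum_{k\neq j}K(\xi_j-\xi_k)+L^{3/4}\qquad(j=1,\ldots,n).
\end{equation}

\subsection{Heisenberg positions}
Take $L=n$ and $u=f'-a$, with $f$ a real function on $G$ and $a\in\R$. Define
\begin{equation}\label{XPhi}
X_u:=e^{inQ_f}\sum_j(x_j-na)_+\,e^{-inQ_f},\qquad \Phi_u(z):=\max_{B\subset\{1,\ldots,n\}}Z_B^{\rm cl}(z).
\end{equation}
For $f=\tau E$, the operator $X_u$ is the twice integrated particle density at time $n\tau$. In a gas of positive density it is of order $n^2$.

\begin{theorem}\label{position:thm}
In both cases {\rm(C)} and {\rm(L)}, one has for large $n$ that
\[
\|\Phi_uV\bF-V\bF X_u\|\leq Cn^{3/2}
\]
in operator norm, with $C$ independent of $a$.
\end{theorem}

\begin{proof}
Conjugation by $e^{in\sum_jf(\xi_j)}$ maps $Y_B-na|B|$ to $Z_B$. The operator
\[
T:=e^{inQ_f}\prod_j\bigl(1+e^{\alpha(x_j-na)}\bigr)e^{-inQ_f}
\]
commutes with $X_u$, and $T\geq e^{\alpha X_u}$. Let $\Psi$ be a unit vector in the range of $\one(m\leq X_u<m+1)$, and put $\psi:=\bF\Psi$ and $\psi':=\bF T^{-1}\Psi$. Since $\sum_j(x_j-na)_+=\max_k\sum_{j\leq k}(x_j-na)$, Proposition \ref{dual:prp} shows that $\psi$ and $\psi'$ lie in the range of $\one(Z_B\leq m+1)$ for every $B$, and that
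\[
\psi=\sum_Be^{\alpha Z_B}\psi',\qquad\|\psi'\|\leq e^{-\alpha m}.
\]
With $\theta=n^{-1/2}\leq\alpha$, Lemma \ref{packet:lem} gives
\begin{align*}
\|e^{\theta\Phi_u}V\psi\|&\leq\sum_B\|e^{\theta Z_B^{\rm cl}}V\psi\|\leq C^ne^{\theta m},\\
\|e^{-\theta\Phi_u}V\psi\|&\leq\sum_B\|e^{-\theta Z_B^{\rm cl}}Ve^{\alpha Z_B}\psi'\|\leq C^n\max_B\|e^{(\alpha-\theta)Z_B}\psi'\|\leq C^ne^{-\theta m}.
\end{align*}
Let $\ell:=\lceil C_1n^{3/2}\rceil$, and let $\Pi_j$ and $\Pi'_j$ be the spectral projections of $X_u$ and $\Phi_u$ for $[j\ell,(j+1)\ell)$. If $C_1$ is large, then for $|r|\geq2$
\[
\|\Pi'_{j+r}V\bF\Pi_j\|\leq\ell\,C^ne^{-C_1n(|r|-1)}\leq e^{-|r|}.
\]
Replacing $X_u$ by $\ell\sum_jj\Pi_j$ and $\Phi_u$ by $\ell\sum_jj\Pi_j'$ costs at most $2\ell$. What remains is $\ell\sum_rr\sum_j\Pi'_{j+r}V\bF\Pi_j$. By orthogonality, the norm of the inner sum is the supremum of the norms of its terms. The total is thus $O(\ell)$.
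\end{proof}

\section{Thermodynamics}\label{sec4}

\subsection{The Yang-Yang formula}
Let $H_{n,L}$ be the Hamiltonian in the box $\max_j|x_j|<L/2$. In case (C) this means Dirichlet conditions, and in case (L) the compression of $H$. For $\beta>0$ and $\mu\in\R$ put
\[
\Xi_L(\beta,\mu):=\sum_{n\geq0}\operatorname{Tr}e^{-\beta(H_{n,L}-\mu n)},\qquad\varepsilon_0:=\beta(E-\mu).
\]

\begin{theorem}[Asymptotic Bethe Ansatz]\label{pressure:thm}
In both cases {\rm(C)} and {\rm(L)}, and for all $\beta>0$ and $\mu\in\R$, the equation
\begin{subequations}
\begin{equation}\label{YY}
\varepsilon(\xi)=\beta(E(\xi)-\mu)-\frac1{2\pi}\int_GK(\xi-\eta)\log\bigl(1+e^{-\varepsilon(\eta)}\bigr)d\eta
\end{equation}
has a unique solution with $\varepsilon-\varepsilon_0$ bounded, and
\begin{equation}\label{pressure}
\lim_{L\to\infty}\frac1L\log\Xi_L(\beta,\mu)=p:=\frac1{2\pi}\int_G\log\bigl(1+e^{-\varepsilon(\xi)}\bigr)d\xi .
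\end{equation}
\end{subequations}
\end{theorem}

In terms of $h=\varepsilon-\varepsilon_0$, Eq.~\eqref{YY} reads
\begin{equation}\label{contraction}
\begin{aligned}
h&=-\sK\log(1+e^{-\varepsilon_0-h})&&(g\leq1),\\
h&=\sK'\bigl(h+\log(1+e^{-\varepsilon_0-h})\bigr)&&(g\geq1).
\end{aligned}
\end{equation}
By Lemma \ref{kernel:lem} the right-hand sides are contractions of $L^\infty(G)$. So the solution exists, is unique, and is continuous. The next two subsections prove Eq.~\eqref{pressure}.

\subsection{Upper bound}
\emph{Step 1: truncation.} In case (L) the particle number and the energy in the box are $O(L)$. In case (C), $H_{n,L}$ dominates the Hamiltonian of free fermions, so $\Xi_L\leq e^{CL}$ for any $\beta,\mu$. The levels for which energy plus particle number exceeds $RL$ then contribute at most $e^{-\beta RL/2}\,\Xi_L(\beta/2,2\mu+1)$, which is less than $1$ for large $R$. Let $D(n,U)$ be the number of eigenvalues of $H_{n,L}$ not exceeding $U$. In both cases we get, for a suitable $R$,
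\begin{equation}\label{trunc}
\Xi_L\leq2+C\sum_{1\leq n\leq RL}\ \sum_{U\in\Z,\,|U|\leq RL}D(n,U)e^{-\beta(U-\mu n)} .
\end{equation}

\emph{Step 2: passage to phase space.} Let $\mathsf{A}$ be the orthogonal projection onto the antisymmetric functions, and put $d\mathfrak{m}_n:=\|\mathsf{A}\chi_z\|^2dz$. Write $m_z:=L^{-1}\sum_j\delta_{\xi_j}$, and $s_m:=\frac1{2\pi}+\sK m$ for a finite measure $m$. Let $\mathcal{A}_n$ be the set of $z$ such that
\[
\sum_jE(\xi_j)\leq(R+1)L,\qquad |y_j|/L\leq\pi s_{m_z}(\xi_j)+2L^{-1/4}\quad(j=1,\ldots,n).
\]
If $D=D(n,U)>0$, choose $D$ orthonormal test functions in the box, each of mean energy at most $U+1$, and average their Husimi measures. By Bessel's inequality, the resulting probability measure is dominated by $\mathfrak{m}_n/D$. Under it, $\sum_jE(\xi_j)$ is bounded below by $-CL$ and has mean at most $U+C$, because $E*\chi^2=E+O(1/L)$. By Markov's inequality, $\sum_jE(\xi_j)\leq U+\sqrt L$ with probability at least $c/\sqrt L$. In view of Eq.~\eqref{box},
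\[
D(n,U)\leq C\sqrt L\;\mathfrak{m}_n\Bigl(\mathcal{A}_n\cap\Bigl\{\sum_jE(\xi_j)\leq U+\sqrt L\Bigr\}\Bigr).
\]
Inserting this in Eq.~\eqref{trunc} gives
\begin{equation}\label{phase}
\Xi_L\leq 2+e^{o(L)}\sum_{1\leq n\leq RL}\int_{\mathcal{A}_n}e^{-\sum_j\varepsilon_0(\xi_j)}d\mathfrak{m}_n .
\end{equation}

\emph{Step 3: a Berezin-Lieb bound} (cf.\ \cite{lie}). Let $\phi\geq0$ be integrable on $\hat G\times G$, and let $T_\phi:=V^*\phi V$ in the one-particle space. Put $\phi^\sharp(z):=\langle T_\phi\chi_z,\chi_z\rangle$. By Jensen's inequality,
\begin{equation}\label{BL}
\sum_{n\geq0}\int\prod_j\phi(z_j)\,d\mathfrak{m}_n=\sum_{n\geq0}\operatorname{Tr}(\mathsf{A}T_\phi^{\otimes n})=e^{\operatorname{Tr}\log(1+T_\phi)}\leq e^{\int\log(1+\phi^\sharp)dz}.
\end{equation}
Here $\phi^\sharp$ is the convolution of $\phi$ with a probability density of width $O(\sqrt L)$ in $y$ and $O(1/\sqrt L)$ in $\xi$.

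\emph{Step 4: choice of $\phi$.} For every finite positive measure $m$ on $G$ there is a bounded continuous $h$ such that
\begin{equation}\label{Imh}
I(m,h):=\int(s_m)_+\log(1+e^{-\varepsilon_0-h})\,d\xi+\int h\,dm\leq p .
\end{equation}
Indeed, suppose first that $m\leq(s_m)_+d\xi$. Then $m=\vartheta s_m\,d\xi$ with $0\leq\vartheta\leq1$, so $s_m>0$ by Lemma \ref{kernel:lem}. As $K$ is even, $h=\varepsilon-\varepsilon_0$ gives $I(m,h)=p$. Otherwise there is an $h_1\geq0$ in $C_c(G)$ with $\int h_1dm>\int h_1(s_m)_+d\xi$, and then $I(m,-rh_1)\to-\infty$ as $r\to\infty$.

The measures $m_z$ occurring in Eq.~\eqref{phase} lie in a fixed weakly compact set. Take $m$ in this set, $h$ as in Eq.~\eqref{Imh}, $\eta>0$, and
\[
\phi(y,\xi):=e^{-\varepsilon_0(\xi)-h(\xi)}\,\one\bigl(|y|/L\leq\pi s_m(\xi)+\eta\bigr).
\]
Weak convergence of measures implies uniform convergence of their convolutions with $K$. So if $L$ is large, $z\in\mathcal{A}_n$, and $m_z$ lies in a small weak neighborhood of $m$, then
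\[
e^{-\sum_j\varepsilon_0(\xi_j)}\leq e^{L(\int h\,dm+\eta)}\prod_j\phi(z_j).
\]
Since $\|\phi^\sharp-\phi\|_1=o(L)$, Eq.~\eqref{BL} bounds the contribution of this neighborhood to Eq.~\eqref{phase} by $\exp(L(I(m,h)+C_h\eta)+o(L))$. Given $\eta'>0$, we choose $\eta$ such that $C_h\eta<\eta'$ and cover the compact set by finitely many such neighborhoods. It follows that $\limsup L^{-1}\log\Xi_L\leq p$.

\subsection{Lower bound}
Let $\vartheta:=(1+e^\varepsilon)^{-1}$, let $s$ be the corresponding solution from Lemma \ref{kernel:lem}, and put $\varrho:=\vartheta s$. These functions are continuous, $\inf s>0$, $\sup\vartheta<1$, and in case (C) $\vartheta$ has Gaussian decay. With
\[
\mathsf{h}(\vartheta):=-\vartheta\log\vartheta-(1-\vartheta)\log(1-\vartheta)=\log(1+e^{-\varepsilon})+\varepsilon\vartheta,
\]
Eq.~\eqref{YY} yields
\begin{equation}\label{entropy}
\int\bigl(s\,\mathsf{h}(\vartheta)-\varepsilon_0\varrho\bigr)d\xi=p .
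\end{equation}

\emph{Step 1: a trial space.} Fix a small $\eta>0$. Divide $G$ (in case (C), a large compact interval) into intervals $I_r$ with centers $\bar\xi_r$ and small length $\ell$, and put $\ell':=(1-\eta)\ell$. Choose real $b_r\in C_c^\infty(I_r)$ such that the $\ell'$-periodization of $b_r^2$ on $\R$ equals $1/\ell'$. The functions
\begin{equation}\label{modes}
b_r(\xi)e^{-iy\xi},\qquad y\in\tfrac{2\pi}{\ell'}\Z,\quad|y|\leq(1-\eta)\pi Ls(\bar\xi_r),
\end{equation}
are orthonormal, and there are $(1-\eta)^2L\ell s(\bar\xi_r)+O(1)$ of them for each $r$. Let $\mathcal{T}$ be spanned by the Slater determinants that contain exactly $n_r:=\lfloor L\ell\varrho(\bar\xi_r)\rfloor$ of these functions for each $r$, and let $n:=\sum_rn_r$. Let $U$ be the supremum of $\sum_jE(\xi_j)$ over the supports of the elements of $\mathcal{T}$. By Stirling's formula and Eq.~\eqref{entropy},
\begin{equation}\label{count}
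\lim_{L\to\infty}\frac1L\bigl(\log\dim\mathcal{T}-\beta(U-\mu n)\bigr)
\end{equation}
is as close to $p$ as we wish, provided $\eta$ is small and the partition is fine and large enough.

\emph{Step 2: the trial states lie in the box.} On these supports, $L^{-1}\sum_kK(\,\cdot-\xi_k)$ is uniformly close to $K*\varrho=2\pi s-1$. So for given $\eta$ we can choose the partition such that, for some $c\in(0,\frac14)$ and all large $L$,
\[
y-\frac12\sum_{k\neq1}K(\xi_1-\xi_k)\leq(\tfrac12-2c)L
\]
whenever $\xi_1\in I_r$ and $y$ is as in Eq.~\eqref{modes}. Fix $\xi_2,\ldots,\xi_n$. The spectral component of the function \eqref{modes} at the value $Y$ of $Y_{\{1\}}$ is an oscillatory integral with amplitude $b_r$. Its phase has derivative $Y-y+\frac12\sum_{k\neq1}K(\xi_1-\xi_k)$ and higher derivatives $O(L)$. For $Y\geq(\frac12-c)L$, repeated partial integration shows that this component is $O(Y^{-N})$ for every $N$. As a function of $\xi_1$, an element of $\mathcal{T}$ is a combination of $O(L)$ orthonormal functions \eqref{modes}. Hence, uniformly for unit vectors $\psi\in\mathcal{T}$ and for every $N$,
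\[
\|\one(Y_{\{1\}}>M)\psi\|=O(M^{-N})\qquad\bigl(M\geq(\tfrac12-c)L\bigr).
\]
Apply Corollary \ref{edge:cor} to $\Psi=\bF^{-1}\psi$ with $r=cm$, sum over the integers $m\geq L/2-3$, and repeat the argument for the reflected state. We find that the part of $\Psi$ outside $\max_j|x_j|\leq L/2-2$ has norm $O(L^{-N})$.

\emph{Step 3: cutoff.} Multiply $\Psi$ by $\zeta(x_1)\zeta(x_n)$, where $0\leq\zeta\leq1$ is smooth, has $|\zeta'|\leq2$, equals $1$ for $|x|\leq L/2-2$ and vanishes for $|x|\geq L/2-1$. The norm changes by $O(L^{-N})$. The energy form increases by at most $O(\sqrt L)$. In case (L) this is because $\|H\|=O(L)$. In case (C) it is because the potential is nonnegative and $\|\nabla\Psi\|^2=O(L)$. By the min-max principle, $H_{n,L}$ has at least $\dim\mathcal{T}$ eigenvalues below $U+O(\sqrt L)$. Together with Eq.~\eqref{count}, this gives $\liminf L^{-1}\log\Xi_L\geq p$ and completes the proof of Theorem \ref{pressure:thm}. \qed

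\subsection{Ground state and Morse term}

\begin{corollary}
Let $\Omega_L:=\min_n\inf\operatorname{spec}(H_{n,L}-\mu n)$. Then
\[
\lim_{L\to\infty}\frac{\Omega_L}{L}=\frac1{2\pi}\int_G\min(\varepsilon_\infty,0)\,d\xi,
\]
where $\varepsilon_\infty$ is the unique solution of $\varepsilon_\infty=E-\mu+\sK\min(\varepsilon_\infty,0)$ with $\varepsilon_\infty-E$ bounded.
\end{corollary}

\begin{proof}
For $\beta>1$ we have $e^{-\beta\Omega_L}\leq\Xi_L(\beta,\mu)\leq e^{-(\beta-1)\Omega_L}\Xi_L(1,\mu)$. It thus suffices to compute the limit of $-p/\beta$ as $\beta\to\infty$. Now $\beta^{-1}\log(1+e^{-\beta r})\to-\min(r,0)$ uniformly in $r$, and the contraction constants in Eq.~\eqref{contraction} do not depend on $\beta$. Hence $\varepsilon_\infty$ exists and is unique, and $\varepsilon/\beta\to\varepsilon_\infty$ uniformly. Dominated convergence finishes the proof.
\end{proof}

\begin{corollary}
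Let $\mathcal{H}$ be the symmetrized lattice Hamiltonian with Morse term of \cite[Sec.~4]{die-ems:morse}, with $\hat t_0>0$. Eq.~\eqref{pressure} remains true if $H_{n,L}$ is replaced by the compression of $\mathcal{H}$ to the partitions with $\lambda_1+g(n-1)\leq L$.
\end{corollary}

\begin{proof}
Put $z_j:=q^{\lambda_j}t^{n-j}$, so that $\sum_jz_j\leq(1-t)^{-1}$. The hopping amplitude of the $j$th particle in $\mathcal{H}$ is that in $H$ times $1+O(z_j)$. The diagonal of $\mathcal{H}$ is a fixed linear combination of the sums
\[
\sum_jz_j^m\prod_{k\neq j}\frac{z_j-t^{\pm1}z_k}{z_j-z_k}\qquad(m=1,2),
\]
since those with $m=0$ cancel the additive constant in $\mathcal{H}$. Such a sum is $(1-t^{\pm1})^{-1}$ times the coefficient of $u^m$ in $\prod_k(1-t^{\pm1}uz_k)/(1-uz_k)$, and is therefore bounded. So $\mathcal{H}$ differs from the compression of $H$ to $\lambda_n\geq0$ by an operator of norm $O(1)$. After a lattice translation, the present box lies between the centered boxes of lengths $L\pm2$, and the min-max principle applies.
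\end{proof}

\section{Hydrodynamics}\label{sec5}
This section concerns case (L). We take $L=n$ and write $v:=E'$. Convolutions act on the variable $\xi$.

\subsection{Local charges}
For real $\varphi\in C_c^1(\R)$ and a real trigonometric polynomial $h=h_0+f'$, with $h_0$ constant, define
\begin{equation}\label{charge}
\mathcal{Q}(\varphi,h):=h_0\sum_j\varphi(x_j/n)+i\Bigl[Q_f,\,n\sum_j\int_{-\infty}^{x_j/n}\varphi\Bigr].
\end{equation}
This is the conserved charge $Q_h$ with each hop weighted by the average of $\varphi$ along it. In particular, $h=1$ and $h=E$ give the densities of particles and of energy. We say that unit vectors $\Psi_n\in\ell^2(\mathcal{C}_n)$ have the \emph{profile} $\rho$, a finite measure on $\R\times G$, if for all such $\varphi$ and $h$
\[
\lim_{n\to\infty}\Bigl\|\Bigl(\frac1n\mathcal{Q}(\varphi,h)-\int\varphi(a)h(\xi)\,d\rho\Bigr)\Psi_n\Bigr\|=0 .
\]

\begin{lemma}\label{local:lem}
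Let $X:=\sum_j(x_j-a)_+$. For every real trigonometric polynomial $f$, the norm of $[Q_f,[Q_f,X]]$ is bounded uniformly in $n$ and $a$.
\end{lemma}

\begin{proof}
For $d\neq0$ let $Q_{[d]}$ be the charge with symbol $\sum_je^{id\xi_j}$. By Newton's identities it is a fixed polynomial in the $S_l$ or in their adjoints. So $(Q_{[d]}\Psi)(x)=\sum_\nu A_\nu(x)\Psi(x+\nu)$, where the nonzero entries of $\nu\in\Z^n$ have the sign of $d$ and add up to $d$. Each $A_\nu(x)$ is a combination of boundedly many products of factors $w$, taken along monotone paths from $x$ to $x+\nu$. The factor of a pair $j,j'$ is $1+O(t^{|j-j'|})$, and it occurs only when one of the two particles moves. In particular, $|A_\nu|\leq C$.

To \emph{cut} the system at the label $k$ means to delete the factors $w$ of all pairs $j\leq k<j'$ and to drop the constraint $\lambda_k\geq\lambda_{k+1}$. This changes $A_\nu(x)$ by $O(e^{-c\operatorname{dist}(k,\operatorname{supp}\nu)})$. The cut system is the tensor product of two smaller systems. The generating function of the $S_l$ factorizes, so $Q_{[d]}$ becomes $Q_{[d]}\otimes1+1\otimes Q_{[d]}$.

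The matrix of $[Q_{[d']},[Q_{[d]},X]]$ is the sum over $\nu,\nu'$ of the entries
\[
D_{\nu\nu'}(x):=A_{\nu'}(x)A_\nu(x+\nu')\,\delta_\nu X(x+\nu')-A_\nu(x)A_{\nu'}(x+\nu)\,\delta_\nu X(x)
\]
placed at $(x,x+\nu+\nu')$. Here $\delta_\nu X(x):=X(x+\nu)-X(x)$ is bounded by $|d|$, and terms that leave $\mathcal{C}_n$ are zero. Let $J:=\operatorname{supp}\nu\cup\operatorname{supp}\nu'$. We claim that
\begin{equation}\label{cluster}
|D_{\nu\nu'}(x)|\leq Ce^{-c\operatorname{diam}J}.
\end{equation}
Indeed, a cut in the middle of the largest gap of $J$ produces an error of this size, because $|J|\leq|d|+|d'|$. After the cut $D_{\nu\nu'}$ vanishes. For either one of $\nu,\nu'$ has support on both sides, and then its coefficient is zero, or they lie on opposite sides, and then the two terms cancel.

Now fix $x$, and let $k$ be the number of $j$ with $x_j>a$. Define $\tilde D_{\nu\nu'}$ in the same way for the system cut at $k$, with $\tilde X:=x_1+\cdots+x_k$ in place of $X$. It also obeys Eq.~\eqref{cluster}. If $\operatorname{dist}(k,J)$ exceeds a constant, no moving particle crosses $a$, since the spacings are at least $g$. Therefore $|D_{\nu\nu'}(x)-\tilde D_{\nu\nu'}(x)|\leq Ce^{-c\operatorname{dist}(k,J)}$. The two bounds together give $\sum_{\nu,\nu'}|D_{\nu\nu'}(x)-\tilde D_{\nu\nu'}(x)|\leq C$. In the cut system, $[Q_{[d]},\tilde X]=d\,Q_{[d]}\otimes1$ commutes with $Q_{[d']}$, so the $\tilde D_{\nu\nu'}$ add up to the zero matrix. Thus the Hermitian matrix $[Q_f,[Q_f,X]]$ has bounded absolute row sums, and Schur's test applies.
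\end{proof}

The same cutting argument gives $|A_\nu|\leq Ce^{-c\operatorname{diam}\operatorname{supp}\nu}$. So the commutator in Eq.~\eqref{charge} maps a position eigenstate to a vector of norm $O(\sqrt n)$. Position eigenstates with a limiting density $r(a)$, such as domain walls, therefore have the profile $r(a)\,da\,d\xi/2\pi$.

\subsection{The macroscopic problem}
Let $\mathcal{P}$ be the set of compactly supported probability densities $\sigma(y,\xi)\leq\frac1{2\pi}$ on $\R\times G$. For $\sigma\in\mathcal{P}$ with $\xi$-marginal $m$, and for real $u\in C(G)$, put
\begin{gather*}
M(y,\xi):=\int_{y+\frac12K*m(\xi)}^\infty\sigma(y',\xi)\,dy',\\
\Phi(\sigma;u):=\max_{0\leq\omega\leq\sigma}\Bigl(\iint(y+u)\,\omega\,dy\,d\xi-\frac12\int N_\omega\;K*(m-N_\omega)\,d\xi\Bigr),
\end{gather*}
where $N_\omega$ is the $\xi$-marginal of $\omega$. The maximum exists by weak compactness.

\begin{lemma}\label{macro:lem}
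{\rm(i)} The equation $N(\xi)=M(-u(\xi)-K*N(\xi),\xi)$ has a unique bounded solution $N[u]$, and $\|N[u]-N[\tilde u]\|_\infty\leq C\|u-\tilde u\|_\infty$. Moreover,
\[
\Phi(\sigma;u+sh)-\Phi(\sigma;u)=s\int hN[u]\,d\xi+O(s^2\|h\|_\infty^2).
\]
The constants do not depend on $\sigma$.

{\rm(ii)} If $\sigma_z:=n^{-1}\sum_j\delta_{(y_j/n,\xi_j)}$ tends weakly to $\sigma$ as $n\to\infty$, with supports in a fixed compact set, then $n^{-2}\Phi_u(z)\to\Phi(\sigma;u)$.

{\rm(iii)} The function $\rho(a,\tau,\xi):=-\partial_aN[\tau v-a](\xi)$ is bounded and nonnegative, satisfies $1+K*\rho>0$, and is a weak solution of
\begin{subequations}\label{GHD}
\begin{gather}
\partial_\tau\rho+\partial_a(v^{\rm eff}\rho)=0,\\
v^{\rm eff}(\xi)=v(\xi)+\int_GK(\xi-\eta)\rho(\eta)\bigl(v^{\rm eff}(\eta)-v^{\rm eff}(\xi)\bigr)d\eta .
\end{gather}
\end{subequations}
\end{lemma}

\begin{proof}
(i) By the first variation, a maximizer $\omega$ is the restriction of $\sigma$ to the set $y+u-\frac12K*m+K*N_\omega>0$. So $N_\omega$ solves the equation. The function $M$ is nonincreasing and $\frac1{2\pi}$-Lipschitz in $y$. The difference $\delta N$ of two solutions, with data differing by $\delta u$, thus satisfies
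\[
2\pi(\delta N)^2\leq\delta N\,(\delta u+K*\delta N).
\]
Since $1-\kappa_g\geq\min(1,g)$, integration gives $\|\delta N\|_2\leq C\|\delta u\|_2$. The displayed inequality then gives $\|\delta N\|_\infty\leq C\|\delta u\|_\infty$. Finally, the increment of $\Phi$ lies between $s\int hN[u]$ and $s\int hN[u+sh]$.

(ii) The number $n^{-2}Z_B^{\rm cl}$ is the functional being maximized, evaluated at $\sigma_z$ and at its part $\omega_B$ with $j\in B$. This functional is jointly weakly continuous. Every limit of the $\omega_B$ lies between $0$ and $\sigma$. Conversely, every $0\leq\omega\leq\sigma$ is such a limit: select the appropriate fraction of the points in each cell of a fine partition.

(iii) Let $N:=N[\tau v-a]$, $\jmath:=\partial_\tau N$ and $b:=a-\tau v-K*N$, so that $N=M(b,\xi)$. By (i), $N$ and $b$ are Lipschitz in $(a,\tau)$. Wherever both are differentiable, the properties of $M$ force $2\pi\nabla N=-\vartheta\nabla b$ for some $\vartheta\in[0,1]$. That is, almost everywhere
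\[
2\pi\rho=\vartheta(1+K*\rho),\qquad2\pi\jmath=\vartheta(v+K*\jmath).
\]
Lemma \ref{kernel:lem} shows that $1+K*\rho$ is bounded below by a positive constant, whence $\rho\geq0$. With $v^{\rm eff}:=(v+K*\jmath)/(1+K*\rho)$ we get $\jmath=v^{\rm eff}\rho$, and both equations follow.
\end{proof}

\subsection{The Euler limit}

\begin{theorem}[Generalized hydrodynamics]\label{hydro:thm}
Let $q,t\in(0,1)$, and let $\Psi_n$ be unit vectors supported in $\max_j|x_j|\leq Rn$ that have a profile $\rho_0$. Then $\rho_0$ has a bounded density. For every $\tau\in\R$ the vectors $e^{-in\tau H}\Psi_n$ have a profile $\rho(\cdot,\tau,\cdot)$, and $\rho$ is a weak solution of Eqs.~\eqref{GHD}.

This solution is determined by $\rho_0$ as follows. With $N_0(a,\xi):=\int_a^\infty\rho_0(a',\xi)\,da'$, the relation
\begin{subequations}
\begin{equation}\label{M0}
M\bigl(a-K*N_0(a,\xi),\xi\bigr)=N_0(a,\xi)
\end{equation}
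defines a function $M$. Then $\rho=-\partial_aN$, where $N(a,\tau,\cdot)$ is the unique bounded solution of
\begin{equation}\label{fixed}
N(a,\tau,\xi)=M\bigl(a-\tau v(\xi)-K*N(a,\tau,\xi),\xi\bigr).
\end{equation}
\end{subequations}
\end{theorem}

\begin{proof}
Let $z$ be distributed according to the Husimi measure of $\Psi_n$. By Eq.~\eqref{box}, $\sigma_z$ is supported in a fixed compact set with probability tending to one. Every subsequence therefore has a further subsequence along which $\sigma_z$ converges in law to a random measure $\sigma$.

We first check that $\sigma\in\mathcal{P}$ almost surely. Let $\phi\geq0$ be in $C_c(\R\times G)$, and let $T:=V^*\phi(y/n,\xi)V$ in the one-particle space. An expansion of $\bF\Psi_n$ in Slater determinants of eigenvectors of $T$ shows that, for every $r$,
\[
\mathbb{E}\sum_{j_1,\ldots,j_r\ \text{distinct}}\ \prod_{l=1}^r\phi(y_{j_l}/n,\xi_{j_l})\leq(\operatorname{Tr}T)^r .
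\]
Dividing by $n^r$ and passing to the limit gives $\mathbb{E}(\int\phi\,d\sigma)^r\leq(\frac1{2\pi}\iint\phi)^r$. Letting $r\to\infty$ yields $\sigma\leq\frac1{2\pi}$. We denote by $\rho^\sigma$ the associated solution from Lemma \ref{macro:lem}.

Fix $\tau$ and $\varphi$, and let $h$ be either $1$ or the derivative $f'$ of a real trigonometric polynomial. Consider the bounded operators
\[
A(s):=n^{-2}\int\varphi'(a)\,X_{\tau v-a+sh}\,da .
\]
By Eqs.~\eqref{XPhi} and \eqref{charge}, $A'(0)=n^{-1}e^{in\tau H}\mathcal{Q}(\varphi,h)e^{-in\tau H}$. Moreover $\|A''(s)\|\leq C$. This is clear for $h=1$, and it follows from Lemma \ref{local:lem} for $h=f'$. Hence $A'(0)=(A(s)-A(0))/s+O(s)$ in norm. By Theorem \ref{position:thm} we obtain, for fixed $s>0$ and any $d\in\R$,
\[
\|(A'(0)-d)\Psi_n\|=\bigl(\mathbb{E}|\Delta_s(z)-d|^2\bigr)^{1/2}+O(s)+O_s(n^{-1/2}),
\]
where
\[
\Delta_s:=\frac1{sn^2}\int\varphi'(a)\bigl(\Phi_{\tau v-a+sh}-\Phi_{\tau v-a}\bigr)da
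\]
is bounded by $\|\varphi'\|_1\|h\|_\infty$. Let $n\to\infty$ along the subsequence, and then $s\to0$. Lemma \ref{macro:lem} and a partial integration in $a$ give
\begin{equation}\label{limit}
\lim_n\Bigl\|\Bigl(\frac1n\mathcal{Q}(\varphi,h)-d\Bigr)e^{-in\tau H}\Psi_n\Bigr\|^2
=\mathbb{E}\Bigl|\iint\varphi\,h\,\rho^\sigma(a,\tau,\xi)\,da\,d\xi-d\Bigr|^2 .
\end{equation}

Take $\tau=0$, $d=\int\varphi h\,d\rho_0$, and a countable determining family of pairs $\varphi,h$. It follows that $\rho^\sigma(\cdot,0,\cdot)=\rho_0$ almost surely. Since $N[-a]=0$ for large $a$, this means that $N[-a]=N_0(a,\cdot)$. So the function $M$ belonging to $\sigma$ satisfies Eq.~\eqref{M0}. The map $a\mapsto a-K*N_0(a,\xi)$ is continuous and onto $\R$, so Eq.~\eqref{M0} determines $M(\cdot,\xi)$ for almost all $\xi$. Consequently $\rho^\sigma$ is almost surely the function $\rho$ given by Eq.~\eqref{fixed}, whatever the subsequence. Eq.~\eqref{limit} with $d=\iint\varphi h\rho$ now proves the claim at time $\tau$.
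\end{proof}

\begin{remark}
In case (L) the proofs of Theorems \ref{pressure:thm} and \ref{hydro:thm} apply unchanged when $E$ is any real trigonometric polynomial and $H=Q_E$. They thus cover the corresponding generalized Gibbs ensembles and the higher flows.
\end{remark}

\begin{remark}
We have not proved Theorem \ref{hydro:thm} in case (C), where Theorem \ref{position:thm} is available but an analog of Lemma \ref{local:lem} is missing. Nor have we treated the hydrodynamic reflection at the Morse wall. There the dual integrals of \cite[Sec.~6]{die-ems:morse} contain lower-order terms that are not of the form \eqref{expsum}.
\end{remark}

\end{document}
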